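\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{The periodic Lorentz gas beyond the Boltzmann-Grad time scale, in every space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a point particle bouncing between balls of radius $r<\frac12$ centered at the points of $\Z^d$, for any $d\ge2$. We prove that the transfer map from one obstacle to the next mixes exponentially fast, at a rate that does not deteriorate as $r\to0^+$. No hypothesis on the complexity of the singularities is made. We deduce that the displacement, divided by $\sqrt{t\log t}$, converges to a Brownian motion, both for fixed $r$ and when $r\to0^+$ and $t\to\infty$ in an arbitrary way. In particular, the Boltzmann-Grad limit of the normalized displacement is uniform in time.

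\medskip\noindent{\bf R\'esum\'e.}
{\bf Le gaz de Lorentz p\'eriodique au-del\`a de l'\'echelle de temps de Boltzmann-Grad.}
En toute dimension, nous \'etablissons le m\'elange exponentiel de l'application de transfert et un principe d'invariance surdiffusif, pour tout rayon $r<\frac12$ et uniform\'ement lorsque $r\to0^+$.
\end{abstract}

\section*{Version fran\c{c}aise abr\'eg\'ee}

Une particule se r\'efl\'echit sur des boules de rayon $r<\frac12$ centr\'ees aux points de $\Z^d$. Le th\'eor\`eme \ref{T-Mix} affirme que la suite de ses sauts d'obstacle \`a obstacle oublie son pass\'e \`a vitesse exponentielle, uniform\'ement lorsque $r\to0^+$. Le th\'eor\`eme \ref{T-IP} en d\'eduit la convergence du d\'eplacement (\ref{Displ}), convenablement normalis\'e, vers un mouvement brownien de variance (\ref{Sigma}), sans relation impos\'ee entre le rayon et le temps. La preuve repose sur deux faits: les collisions presque rasantes sont rares au sens des grandes d\'eviations, et, en leur absence, le co\^ut des singularit\'es n'est que polynomial.

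\section{The Lorentz gas}

Let $d\ge2$ and $0<r<\frac12$. A point particle travels at unit speed in
\[
Z_r=\{x\in\R^d\,|\,\dist(x,\Z^d)>r\}
\]
and is specularly reflected on $\partial Z_r$. If $X_r(t)$ is its position, its displacement in the Boltzmann-Grad scaling is
\begin{equation}\label{Displ}
\cX_r(t)=r^{d-1}\big(X_r(r^{1-d}t)-X_r(0)\big).
\end{equation}

For $d=2$, Caglioti and Golse \cite{CG} found the limit as $r\to0^+$ of the map that transfers the particle from one obstacle to the next. They derived a kinetic equation from it under an independence hypothesis. Marklof and Str\"ombergsson \cite{MS} proved, unconditionally and for all $d$, that any fixed number of consecutive flights has a limit law, and that $\cX_r(t)$ converges in law to a random flight $\cX_0(t)$. Marklof and T\'oth \cite{MT} showed that $\cX_0$ obeys an invariance principle with normalization $\sqrt{t\log t}$, and posed the problem of taking the limits $r\to0^+$ and $t\to\infty$ jointly.

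For fixed $r$ and $d=2$, exponential mixing is due to Chernov \cite{C}, following Young \cite{Y}, and superdiffusion to Sz\'asz and Varj\'u \cite{SV} and Chernov and Dolgopyat \cite{CD}. B\'alint, Bruin and Terhesiu \cite{BBT} treated the joint limit for $d=2$ when $r$ decreases slowly enough, in terms of a mixing rate whose dependence on $r$ was unknown. For $d\ge3$, B\'alint and T\'oth \cite{BT} obtained exponential mixing for billiards with finite horizon, under a hypothesis on the complexity of the singularities that has not been verified in any example (see \cite{Ex}). The horizon of $Z_r$ is infinite. Superdiffusion for fixed $r$ and $d\ge3$ was predicted by Dettmann \cite{D}, and the tail of the free path length on which the prediction rests was established by N\'andori, Sz\'asz and Varj\'u \cite{NSV}.

We prove exponential mixing (Theorem \ref{T-Mix}) and the superdiffusive invariance principle (Theorem \ref{T-IP}) for all $d\ge2$ and all $r<\frac12$, uniformly as $r\to0^+$. For balls centered on $\Z^d$, this settles both the problem at fixed radius and that of the joint limit. It also frees the limit theorems of \cite{CG,MS} from the restriction to a bounded number of collisions: see Corollary \ref{C-Unif}. Touching or overlapping obstacles are not treated.

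The complexity problem arises because, near a tangency, the particle may or may not touch the obstacle, so that the number of possible continuations could grow exponentially. If almost grazing collisions are forbidden, only one continuation remains (Lemma \ref{L-Unique}), and the estimates along $n$ collisions lose only a power of $n$. A separate volume count shows that almost grazing collisions are rare in the sense of large deviations (Proposition \ref{P-Rare}). The surrounding framework of standard pairs, growth lemma and coupling comes from the work of Young, Chernov and Dolgopyat \cite{Y,C,CD}.

\section{The transfer map}

Fix $r_1<\frac12$ and let $0<r\le r_1$. The letters $C,c$ denote positive constants that depend only on $d$ and $r_1$. From now on the unit of length is the radius of the obstacles. Their centers then form the lattice $\cL=r^{-1}\Z^d$, and the gaps between them are at least $c_0=\min(1,r_1^{-1}-2)$. We write $S=\mathbf S^{d-1}$, and $\pi_v$ for the orthogonal projection on $v^\perp$.

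A collision is described by its point of impact $z$ and its incoming velocity $v$, that is, by a point of
\[
\Gamma=\{x=(z,v)\in S\times S\,|\,\theta:=-z\cdot v>0\}.
\]
We call $\theta$ the cosine of the collision. A \emph{path} of length $n$ with \emph{word} $(M_0,\dots,M_{n-1})$, where $M_k\in\cL\setminus\{0\}$, is a sequence $x_0,\dots,x_n$ in $\Gamma$ such that
\begin{equation}\label{Path}
v_{k+1}=v_k+2\theta_kz_k,\qquad z_k+\tau_kv_{k+1}=M_k+z_{k+1},\qquad\tau_k>0.
\end{equation}
Then $\tau_k\ge c_0$ and $\tau_k\asymp|M_k|$. A path may cross other obstacles. Its \emph{clearances} are
\[
\kappa_k=\dist\big([z_k,M_k+z_{k+1}],\,\cL\setminus\{0,M_k\}\big)-1,
\]
and it is an \emph{orbit} if they are all positive. The transfer map $T$ sends $x_0$ to $x_1$ along orbits. It is defined almost everywhere, is invertible, and preserves the probability measure $\mu$ proportional to $\theta\,dz\,dv$. The flight lengths in the scaling (\ref{Displ}) are $s_k=r^d\tau_k$. For $d=2$, the map studied in \cite{CG} records $s_0$ and the impact parameter of $x_1$.

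For two paths with the same word, put $\delta z_k=z_k-z_k'$ and $\delta v_k=v_k-v_k'$. Since all these vectors have length $1$, (\ref{Path}) gives
\begin{equation}\label{Ident}
\begin{aligned}
\delta z_k\cdot\delta v_{k+1}&=\delta z_k\cdot\delta v_k+(\theta_k+\theta_k')|\delta z_k|^2,\\
\delta z_{k+1}\cdot\delta v_{k+1}&=\delta z_k\cdot\delta v_{k+1}+\tfrac12(\tau_k+\tau_k')|\delta v_{k+1}|^2.
\end{aligned}
\end{equation}
The expansion along a path will be measured by $\Lambda_{k,n}=\prod_{k\le i<n}(1+c_0\theta_i)$.

\begin{lemma}\label{L-Two}
Consider a path of length $n$, let $0<k<n$ and $\eps=\Lambda_{0,k}^{-1}+\Lambda_{k,n}^{-1}$. Any other path with the same word satisfies $\theta_k|\delta z_k|^2+c_0|\delta v_k|^2\le8\eps$. Any two paths with this word and a common final point of impact have final velocities within $C\eps^{1/4}$ of each other.
\end{lemma}

\begin{proof}
Let $F_i=\delta z_i\cdot\delta v_i$, so that $|F_i|\le4$. By (\ref{Ident}), the number $\delta z_i\cdot\delta v_{i+1}$ lies between $F_i$ and $F_{i+1}$, and
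\[
F_{i+1}-F_i\ge\theta_i|\delta z_i|^2+c_0|\delta v_{i+1}|^2\ge c_0\theta_i|\delta z_i\cdot\delta v_{i+1}|.
\]
Hence $-4/\Lambda_{0,i}\le F_i\le4/\Lambda_{i,n}$, and the first claim follows by bounding $F_{k+1}-F_{k-1}$. For the two paths in the second claim we have $F_n=0$, and $|\delta v_k|\le C\sqrt\eps$ by the first claim. Thus $c_0|\delta v_n|^2\le F_n-F_k\le C\sqrt\eps$.
\end{proof}

\begin{lemma}\label{L-Unique}
Given $x_0$, $n$ and $\eta>0$, at most one path of length $n$ starting from $x_0$ has all its cosines $\ge\eta/2$ and all its clearances $>-\eta^2/8$.
\end{lemma}

\begin{proof}
Suppose that two such paths share $x_k$ and that $\tau_k<\tau_k'$. The second one crosses the obstacle $M_k$ along a whole chord, at distance $(1-\theta_{k+1}^2)^{1/2}\le1-\eta^2/8$ from its center. This contradicts the bound on $\kappa'_k$.
\end{proof}

A \emph{front} is a $C^{1,1}$ map $V$ from an open subset of $S$ to $S$ such that $(z,V(z))\in\Gamma$,
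\[
(z-z')\cdot(V(z)-V(z'))\ge c_0|V(z)-V(z')|^2,
\]
and $DV=B\pi_V$ with $B$ a symmetric operator on $V^\perp$. Thus $B\ge0$, and $V$ is $c_0^{-1}$-Lipschitz. Bounds on second derivatives are understood almost everywhere. A constant map is a front on a hemisphere. A path is \emph{issued from} $V$ if $v_0=V(z_0)$.

Differentiating (\ref{Path}) gives the classical mirror equations. The outgoing velocity satisfies $\dot v_1=B^+\pi_{v_1}\dot z_0$, where $B^+$ is the sum of the reflected copy of $B$ and of a symmetric operator with eigenvalues $2/\theta_0$ (once) and $2\theta_0$ ($d-2$ times). Moreover
\begin{equation}\label{Mirror}
\dot z_0\cdot\dot v_1\ge2\theta_0|\dot z_0|^2,\qquad
\pi_{v_1}\dot z_1=(I+\tau_0B^+)\pi_{v_1}\dot z_0,\qquad
B_1=B^+(I+\tau_0B^+)^{-1}.
\end{equation}
Here $|\pi_{v_1}\dot z_0|=|\pi_{v_0}\dot z_0|\ge\theta_0|\dot z_0|$, and the volume element of $\pi_v\dot z$ is $\theta\,dz$. By (\ref{Ident}) and (\ref{Mirror}), the map $z_0\mapsto v_1$ is injective on a front. So is $z_0\mapsto z_n$ on the paths with a given word, and the final states of these paths form a front. By (\ref{Mirror}) again, the rays of a front that are tangent to an obstacle form a null set.

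We need a formula for the Jacobian $J=|\det\partial z_0/\partial z_n|$. Fix the word, set $v_0=V(z_0)$, and regard $v_{k+1}$ as the direction of $M_k+z_{k+1}-z_k$. Paths are zeros of the vector field $G$ on $S^n$ defined by
\[
G_k=\pi_{z_k}(v_k-v_{k+1}),\qquad0\le k<n,
\]
in which $z_n$ is a parameter. The derivative of $G$ at a path is the symmetric operator $\cH$ with quadratic form
\begin{equation}\label{Hess}
\dot z_0\cdot DV\dot z_0+\sum_{k<n}\Big(2\theta_k|\dot z_k|^2+\tau_k^{-1}|\pi_{v_{k+1}}(\dot z_{k+1}-\dot z_k)|^2\Big),\qquad\dot z_n=0.
\end{equation}
The derivative of $G$ with respect to $(z_1,\dots,z_n)$ is block triangular, with diagonal blocks $-\pi_{z_k}\pi_{v_{k+1}}/\tau_k$. The ratio of the two determinants is
\begin{equation}\label{Jac}
J=\frac1{\det\cH}\prod_{k<n}\theta_k\theta_{k+1}\tau_k^{1-d}.
\end{equation}
If all cosines are $\ge\eta/2$, then $\cH\ge\eta$. Hence two such paths with the same word, issued from fronts $V$ and $V'$, satisfy
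\begin{equation}\label{Dist}
|\log(J/J')|\le Cn\eta^{-1}\big(\max_k|x_k-x_k'|+|DV(z_0)-DV'(z_0')|\big).
\end{equation}

\begin{proposition}\label{P-Shadow}
Put $\chi=\chi(\eta,n)=c_1(\eta/n)^3$, where $c_1$ is a small constant. Let $(x_k)$ be a path of length $n$ with all cosines $\ge\eta$. Let $\rho\le1$, and let $V$ be a front on the ball $B(z_0,\rho)$ with $|D^2V|\le1/\rho$ and $\eps:=|V(z_0)-v_0|\le\chi\rho$. Set $\sigma=\chi\min(1,\Lambda_{0,n}\rho)$.

Then each $z\in B(z_n,2\sigma)$ is the final point of impact of a path $(x'_k)$ issued from $V$, with the same word, and
\begin{equation}\label{Shadow}
|x_k'-x_k|\le C\eta^{-1}\big(\eps+|z-z_n|/\Lambda_{k,n}\big)\le\eta^2/10.
\end{equation}
As functions of $z$, we have $|D^2v_n'|+|D\log J|+\rho^{-1}|Dz_0'|\le1/\sigma$.
\end{proposition}

\begin{proof}
We continue the zero of $G$ by the implicit function theorem. This is possible as long as $z_0'\in B(z_0,\rho/2)$ and $|x_k'-x_k|\le\eta/8$. In that region $\theta_k'\ge\theta_k/2$ and $\cH\ge\eta$.

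First keep $z=z_n$ and replace $V$ by $V+(1-t)(v_0-V(z_0))$, for $0\le t\le1$. In (\ref{Hess}) this only replaces $2\theta_0'$ by $(v_1'-v_0')\cdot z_0'\ge\eta$. Since $|\partial_tG|\le\eps$, the zero moves by at most $\eps/\eta$.

Next move $z$ along a great circle. By (\ref{Mirror}), $|\pi_{v'_k}\dot z'_k|$ is multiplied by at least $1+c_0\theta_k$ at step $k$, so that $|Dz_k'|\le2/(\eta\Lambda_{k,n})$. This gives (\ref{Shadow}). For small $c_1$ it also shows that the above region is never left.

Each $G_k$ depends on at most three points. Its first and second derivatives are bounded by $C$, except for the term containing $D^2V$. Differentiating $G=0$ twice therefore yields
\[
|D^2z_k'|\le Cn\eta^{-3}\big(1+(\Lambda_{0,n}\rho)^{-1}\big).
\]
The same bound holds for $|D^2v_n'|$, for $\rho^{-1}|Dz_0'|$ and, by (\ref{Dist}), for $|D\log J|$.
\end{proof}

A \emph{cell} is the radial projection on $S$ of a dyadic cube of side $2^{-j}$ in a face of $[-1,1]^d$. Its \emph{size} is $\rho=2^{-j}d$, which exceeds its diameter. A \emph{standard pair} $\ell$ of size $\rho$ consists of:
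\begin{itemize}
\item a cell $Q$ of size $\rho$;
\item a front $V$ on the $\rho$-neighborhood $Q^*$ of $Q$, with $|D^2V|\le1/\rho$ and $\theta\ge6\rho/c_0$;
\item a probability density $f$ on $Q$, with $|D\log f|\le1/\rho$.
\end{itemize}
We identify $\ell$ with the law of $(z,V(z))$ under $f\,dz$. The cosine varies at most by a factor $2$ on $Q^*$, and the restriction of a standard pair to a subcell is standard. In Proposition \ref{P-Shadow}, every cell containing $z_n$ and of size at most $\sigma$ carries a standard pair, made of the final front and of the normalized image of any density with $|D\log f|\le1/\rho$.

\section{Grazing collisions}

Let $\cL^*=r\Z^d$ be the dual lattice. We use the following form of Khintchine's transference theorem (see \cite{H}).

\medskip\noindent{\bf (T)} \emph{If $K$ is an ellipsoid centered at $0$ and $y+K$ contains no point of $\cL$, then there is $p\in\cL^*$ with $p\cdot y\notin\Z$ and $\sup_{x\in K}p\cdot x\le C$.}

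\medskip
For $\lambda\ge1$, a vector $p\in\cL^*\setminus\{0\}$ is called \emph{$(A,\lambda)$-resonant} for $\omega\in S$ if $|p|\le A$ and $|p\cdot\omega|\le A/\lambda$. A segment is \emph{free} if it enters no obstacle.

\begin{lemma}\label{L-Lattice}
(i) A free flight leaving an obstacle with cosine $\theta$ has $s_0\le C\theta^{2-2d}$, and its $A$-neighborhood contains at most $C_A\theta^{2-2d}$ points of $\cL$.

(ii) Let $\lambda\ge1$, and fix a cap of radius $\alpha$ in $S$. The directions in this cap that carry a free segment of length $\lambda$ have measure at most $C\alpha^{d-2}/(r^d\lambda)$. The free flights from the obstacle $0$ with direction in this cap reach at most $C\lambda(1+\alpha\lambda)^{d-2}$ obstacles $M$ with $\lambda\le|M|<2\lambda$.
\end{lemma}

\begin{proof}
(i) No $M\in\cL\setminus\{0\}$ satisfies both $0\le M\cdot v_1\le\tau_0$ and $|\pi_{v_1}M|<\theta^2/2$. Indeed, such an $M$ has $M\cdot v_1>1$, so it projects onto the flight, at a distance less than $\theta^2/2+\sqrt{1-\theta^2}\le1$. The first claim follows from Minkowski's theorem. For the second, cover the neighborhood by cylinders of length $\tau_0$ and diameter $\theta^2/3$. Each contains at most one lattice point.

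(ii) Let $R(\omega)$ be the number of $(A,\lambda)$-resonant vectors, where $A$ is a large constant. The integral of $R$ over a cap of radius $\alpha$ is at most
\[
C\alpha^{d-2}\sum_{0<|p|\le A}\frac1{\lambda|p|}\le\frac{C\alpha^{d-2}}{r^d\lambda}.
\]
By (T), $R(\omega)\ge1$ whenever $\omega$ is within $1/\lambda$ of the direction of a free segment of length $\ge c\lambda$. This proves the first claim.

Apply Poisson summation to a nonnegative majorant of the cylinder $\{|x\cdot\omega|\le2\lambda,\ |\pi_\omega x|\le C\}$ whose Fourier transform is supported in $\{|p|\le1,\ |p\cdot\omega|\le1/\lambda\}$. It shows that the cylinder contains at most $Cr^d\lambda(1+R(\omega))$ lattice points. Each $M$ to be counted lies in this cylinder, with $R(\omega)\ge1$, for all $\omega$ within $1/\lambda$ of the direction of its flight. Integrating over the cap of radius $\alpha+1/\lambda$ bounds the number of these $M$ by $C\lambda^{d-1}(\alpha+1/\lambda)^{d-2}$.
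\end{proof}

A measurable subset $U$ of the domain of a front is \emph{narrow} if there is $\beta\ge0$ such that
\[
B(z)\ge\beta\quad\hbox{and}\quad|V(z)-V(z')|\le\beta+\theta(z)+\theta(z')\qquad\hbox{for all }z,z'\in U.
\]
For $F\ge0$ on $\Gamma$, let $[F]$ be the supremum of $\int_UF(z,V(z))\,\theta\,dz$ over all fronts and all narrow sets. Constant fronts and cells of standard pairs are narrow, with $\beta=0$. In particular
\begin{equation}\label{PairNorm}
\ell(F)\le C\rho^{-d}[F]\quad\hbox{for each standard pair $\ell$ of size $\rho$.}
\end{equation}

\begin{proposition}\label{P-Crude}
For $F\ge0$ and $L\ge1$,
\[
[\theta^{-1/2}F\circ T]\le C[F]\qquad\hbox{and}\qquad[\one_{s_0>L}]\le CL^{-1-c}.
\]
\end{proposition}

\begin{proof}
Consider the part of a narrow set where $\vartheta<\theta\le2\vartheta$, with $\vartheta$ dyadic, and let $\alpha=\beta+\vartheta$. On this part $v_1$ stays in a cap of radius $C\alpha$, $B^+\ge\alpha$, and one eigenvalue of $B^+$ is at least $1/\vartheta$.

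Take the subset that goes to a given obstacle $M$, where $\lambda\le|M|<2\lambda$ with $\lambda$ dyadic. By (\ref{Mirror}), the measure $\theta\,dz$ is expanded by at least $c(\lambda/\vartheta)(1+\alpha\lambda)^{d-2}$. On the image, $B_1\ge c\min(\alpha,1/\lambda)$, while the velocities range over a set of diameter at most $C\min(\alpha,1/\lambda)$. The image is therefore a union of at most $C$ narrow sets.

The number of such $M$ is bounded by Lemma \ref{L-Lattice}(ii), and also by $C(r\lambda)^d$. So the pair $(\vartheta,\lambda)$ contributes at most
\[
C\vartheta^{1/2}\min(1,r^d\lambda\vartheta^{2-d})\,[F].
\]
By Lemma \ref{L-Lattice}(i), only the values $r^d\lambda\le C\vartheta^{2-2d}$ occur. The sum over $\lambda$ is at most $C\vartheta^{1/2}\log(2/\vartheta)[F]$, which is summable over $\vartheta$.

For the second bound, the injective map $z_0\mapsto v_1$ expands $\theta\,dz$ by $\det B^+\ge\alpha^{d-2}/\vartheta$. By Lemma \ref{L-Lattice}(ii), the set where $s_0>L$ contributes at most $C\vartheta/L$. By Lemma \ref{L-Lattice}(i), only $\vartheta\le CL^{-1/(2d-2)}$ occurs.
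\end{proof}

Iterating the first bound, we find a constant $A_0$ such that
\begin{equation}\label{LD}
\Big[\one_{\sum_{k<n}\log(1/\theta_k)>A_0n}\prod_{k<n}\theta_k^{-1/4}\,F\circ T^n\Big]\le e^{-n}[F].
\end{equation}
Outside the event in (\ref{LD}), half of the cosines are at least $e^{-2A_0}$. Hence, by (\ref{PairNorm}),
\begin{equation}\label{Expand}
\ell(\Lambda_{0,n}<e^{cn})\le C\rho^{-d}e^{-n}.
\end{equation}
Proposition \ref{P-Crude} loses a factor $C$ at each collision. We now reduce this loss to $e^\eps$.

\begin{proposition}\label{P-Rare}
For each $\eps>0$ there are $\eta_\eps,C_\eps>0$, independent of $r$, such that for all $n$ and all $F\ge0$
\[
[W_n\,F\circ T^n]\le C_\eps e^{\eps n}[F],\qquad\hbox{where }W_n=\prod_{k<n}\max(1,\eta_\eps/\theta_k)^{1/4}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1.} We claim that, for $n\ge1$ and $\eta\le1$,
\begin{equation}\label{Stretch}
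[\one_{\theta_0,\dots,\theta_n\ge\eta}\,F\circ T^n]\le C(n/\eta)^C[F].
\end{equation}
Put $\rho=\eta/4$ and $\sigma=\chi(\eta,n)\rho$, and choose a $\sigma$-net in $S$ with at most $C\sigma^{1-d}$ points. Sort the orbits counted in (\ref{Stretch}) according to a point $e$ of the net with $|v_0-e|\le\sigma$, their word $w$, and the cell $q\ni z_n$ with size in $(\sigma/2,\sigma]$. The image of a class is narrow, so the class contributes at most $\eta^{-1}[F]\sup J$.

Apply Proposition \ref{P-Shadow} to an orbit of the class and to the constant front $e$. Each point of $q$ ends a path issued from $e$ with word $w$. Let $U_{e,w,q}\subset S$ be the set of initial points of these paths. Deleting the term $DV$ from (\ref{Hess}) can only increase $J$. So (\ref{Dist}) gives
\[
\sup J\le C\sigma^{1-d}|U_{e,w,q}|.
\]
By (\ref{Shadow}) and Lemma \ref{L-Unique}, the sets $U_{e,w,q}$ with a given $e$ are pairwise disjoint. The sum over all classes is thus at most $C\eta^{-1}\sigma^{2-2d}[F]$, which proves (\ref{Stretch}).

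\emph{Step 2.} By (\ref{LD}), it is enough to consider the orbits with $\sum_{k<n}\log(1/\theta_k)\le A_0n$. Let $b(u)$ be the number of $k<n$ with $\theta_k<e^{-u}$. Then $\sum_i2^{i-1}b(2^i)\le A_0n$. Given a large integer $I$, there is therefore a level $u=2^i$, with $I<i\le2I$, such that
\[
b(u)\le\varphi n,\qquad\hbox{where }\varphi=2A_0/(Iu).
\]
Set $\eta_\eps=\exp(-2^{2I})$. Fix the level $u$ and the set of indices with $\theta_k<e^{-u}$. There are at most $(e/\varphi)^{\varphi n}$ such sets, and $W_n$ is at most the product of $\theta_k^{-1/2}$ over the chosen set.

Each index in this set costs a factor $C$, by Proposition \ref{P-Crude}. The other indices form at most $\varphi n+1$ runs. By (\ref{Stretch}) and Proposition \ref{P-Crude}, a run of length $l$ costs $C(le^u)^C$. Since $l\le e^{\varphi l}/\varphi$, the level $u$ contributes in all at most
\[
(Ce^u/\varphi)^{C(\varphi n+1)}[F].
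\]
As $I\to\infty$, both $\varphi u$ and $\varphi\log(1/\varphi)$ tend to $0$. It remains to take $I$ large and to sum over the $I$ levels.
\end{proof}

\section{The growth of fronts}

We first estimate the probability of a near miss during one flight.

\begin{lemma}\label{L-Miss}
If $\ell$ is a standard pair of size $\rho$ and $\vartheta=\inf_{Q^*}\theta$, then $\ell(\kappa_0<t)\le C\vartheta^{-2d}t/\rho$.
\end{lemma}

\begin{proof}
We may assume $t<c_0/2$. Let $E_M\subset Q$ be the set of points whose flight passes within $t$ of the obstacle $M\ne0$ without ending on it. Let $b(z)=|\pi_{v_1}(M-z)|$. On $E_M$ we have $1\le b<1+t$ and $t^*:=(M-z)\cdot v_1\ge c|M|$.

The differential of $b$ is the component of $\pi_{v_1}\dot z+t^*\dot v_1$ along a unit vector of $v_1^\perp$. So (\ref{Mirror}) gives $|Db|\ge c\vartheta|M|$ on $E_M$. Also, $|Db|\le C|M|$ and $|D^2b|\le C(|M|^2+|M|/\rho)$ where $b\ge\frac12$. Consider a ball of radius $c\vartheta\min(\rho,1/|M|)$ centered in $E_M$. In that ball, the derivative of $b$ along some coordinate direction stays $\ge c\vartheta|M|$. Hence $E_M$ fills a fraction at most $Ct/(\vartheta^2\rho)$ of it. Covering $E_M$ by such balls with bounded overlap, and calling their union $E_M^*\subset Q^*$, we get
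\[
|E_M|\le Ct\vartheta^{-2}\rho^{-1}|E_M^*|.
\]

Fix $z\in Q^*$. All the $M$ with $z\in E_M^*$ lie within $C$ of the outgoing ray from $z$. If $M'$ is the longest of them, a free flight from $E_{M'}$ follows this ray within distance $C$ as far as $M'$. By Lemma \ref{L-Lattice}(i), there are at most $C\vartheta^{2-2d}$ such $M$. Summing over $M$ proves the lemma.
\end{proof}

Let $N\ge2$ be an integer, to be chosen below; until then the constants do not depend on $N$. For an orbit of length $N$ starting from a standard pair $\ell$, put $\eta=\min_{k\le N}\theta_k$, $\chi=\chi(\eta,N)$ and
\[
g=\chi\min\Big(1,\ \Lambda_{0,N}\dist(z_0,\partial Q),\ \min_{k<N}\kappa_k\Lambda_{k,N}\Big).
\]
Let $q\ni z_N$ be a cell of size at most $g$. By (\ref{Shadow}), every point of $q$ ends an orbit that starts from $Q$ and has the same word. For each word, keep the maximal cells obtained in this way. They carry standard pairs, which we call the \emph{children} of $\ell$, and $T^N\ell$ is a mixture of them. The child that contains $x_N$ has size $\rho_1\ge g/2$.

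Repeating the construction gives a Markov chain $\ell=\ell_0,\ell_1,\dots$ of standard pairs, with sizes $\rho_i$. Given the chain up to generation $i$, including the symbols $M_0,\dots,M_{iN-1}$, the law of $x_{iN}$ is $\ell_i$.

\begin{lemma}\label{L-Block}
There is a constant $C_2$ such that the random variable $Y$ defined by
\[
\rho_1=\chi^{C_2}\min(1,\Lambda_{0,N}\rho)/Y
\]
satisfies $\ell(Y>y)\le C/y$ for all $y\ge1$.
\end{lemma}

\begin{proof}
Let $\eta_*\le1$ and $\chi_*=\chi(\eta_*,N)$. We claim that, for $k<N$,
\begin{equation}\label{Miss}
\ell\big(\eta\ge\eta_*,\ \kappa_k<t\min(1,\Lambda_{0,k}\rho)\big)\le Ct\chi_*^{-C}.
\end{equation}
For $k=0$ this is Lemma \ref{L-Miss}. For $k\ge1$, let $E$ be the event in (\ref{Miss}). To each orbit in $E$ attach the largest cell $q\ni z_k$ of size at most $\chi_*\min(1,\Lambda_{0,k}\rho)$. For each word $w$ of length $k$, keep the maximal cells.

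By Proposition \ref{P-Shadow}, each of these cells is the image, along paths with word $w$, of a set $U_{w,q}\subset Q^*$. The normalized Lebesgue measure of $U_{w,q}$ is sent to a standard pair. The sets $U_{w,q}$ cover $E$, and they are pairwise disjoint by Lemma \ref{L-Unique}. An orbit of $E$ starting in $U_{w,q}$ has word $w$ and satisfies $\kappa_k<2t\,\mathrm{size}(q)/\chi_*$. By Lemma \ref{L-Miss}, such orbits fill a fraction at most $C\eta_*^{-2d}t/\chi_*$ of $U_{w,q}$. This proves (\ref{Miss}).

Suppose now that $\eta_*\le\eta<2\eta_*$ and $Y>y$, and put $t=2(8\chi_*)^{C_2-1}/y\le1$. Then either $\dist(z_0,\partial Q)<t\rho$, or one of the $N$ events in (\ref{Miss}) occurs. If $C_2$ is large, the total probability is at most $CN\chi_*/y$. We conclude by summing over dyadic $\eta_*$.
\end{proof}

\begin{proposition}\label{P-Growth}
There are $N$ and $a\in(0,1)$, depending only on $d$ and $r_1$, such that the chain started from a standard pair of size $\rho$ satisfies $\E\rho_i^{-a}\le C(1+e^{-ci}/\rho)$ for all $i\ge0$.
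\end{proposition}

\begin{proof}
Put $\rho_*=2^{-N}$, and note that $\Lambda_{0,N}\le1/\rho_*$. Let $Y_j,\chi_j$ be the quantities of Lemma \ref{L-Block} at generation $j$. On the event $E_i=\{\rho_1,\dots,\rho_{i-1}<\rho_*\}$ we have
\[
\rho_i^{-1}\le(\rho_*\rho)^{-1}\,\Lambda_{0,iN}^{-1}\prod_{j<i}Y_j\chi_j^{-C_2}.
\]
Take $b=1/(72C_2)$. We bound the moments of order $3b$ of the three random factors. By (\ref{Expand}), and by Lemma \ref{L-Block} with successive conditioning,
\[
\E\Lambda_{0,iN}^{-3b}\le C\rho^{-d}e^{-c_2iN}\qquad\hbox{and}\qquad\E\prod_{j<i}Y_j^{3b}\le C^i,
\]
for some constant $c_2>0$. Each collision belongs to at most two blocks. So Proposition \ref{P-Rare} and (\ref{PairNorm}) give
\[
\E\prod_{j<i}\chi_j^{-3bC_2}\le(CN/\eta_\eps)^i\,\E W_{iN+1}\le C_\eps\rho^{-d}(CN/\eta_\eps)^ie^{\eps iN}.
\]
Choose $\eps=c_2/2$, and then $N$ large. H\"older's inequality yields $\E(\rho_i^{-b}\one_{E_i})\le C\rho^{-d-1}2^{-i}$, where $C$ may from now on depend on this fixed $N$.

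Splitting according to the last generation $j\in[1,i)$ with $\rho_j\ge\rho_*$, we obtain $\E\rho_i^{-b}\le C(1+2^{-i}\rho^{-d-1})$. Jensen's inequality gives the result with $a=b/(d+1)$.
\end{proof}

A mixture $\nu$ of standard pairs is \emph{$K$-proper} if the chain started from it satisfies $\sup_i\E\rho_i^{-a}\le K$. A standard pair of size $\rho$ is $(C/\rho)$-proper. The measure $\mu$ is a mixture of standard pairs with constant fronts and sizes $\ge c\theta$, and $\theta^{-1}$ is $\mu$-integrable. We can therefore fix $K_0$ such that $\mu$ is $K_0$-proper, and such that $T^{iN}\ell$ is $K_0$-proper as soon as $i\ge C\log(1/\rho)$. We say \emph{proper} for $K_0$-proper.

For a $K$-proper $\nu$ and all $k,n\ge0$, $t\le1$, we have
\begin{equation}\label{Typical}
\nu(\theta_k<t)+\nu(\kappa_k<t)\le CKt^c,\qquad\nu(\Lambda_{k,k+n}<e^{cn})\le CKe^{-cn}.
\end{equation}
For the first bound, condition on the last generation before time $k$, and discard the sizes below a small power of $t$. Then use Proposition \ref{P-Crude}, (\ref{PairNorm}) and (\ref{Miss}), with $\eta_*$ a small power of $t$. For the second, condition on the first generation after time $k$ and use (\ref{Expand}).

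\section{The long-time behavior of the transfer map}

Our main result says that the sequence of jumps $(M_k)$ forgets its past exponentially fast, uniformly in the radius.

\begin{theorem}\label{T-Mix}
Let $d\ge2$ and $r_1<\frac12$. There are $C,c>0$ such that the following holds for all $0<r\le r_1$ and $n\ge1$.

(i) Under $\mu$, the joint law of $(M_k)_{k\le0}$ and $(M_k)_{k\ge n}$ is within $Ce^{-cn}$, in total variation, of the product of its marginals.

(ii) If $\phi$ and $\psi$ are H\"older continuous on $\Gamma$ with exponent $\alpha\in(0,1]$, then
\[
\Big|\int\phi\,(\psi\circ T^n)\,d\mu-\int\phi\,d\mu\int\psi\,d\mu\Big|\le Ce^{-c\alpha n}\|\phi\|_{C^\alpha}\|\psi\|_{C^\alpha}.
\]
\end{theorem}

We shall use the following theorem of Sinai and Chernov \cite{SC}, whose proof was completed in \cite{BCST} for algebraic obstacles such as balls.

\medskip\noindent{\bf (M)} \emph{For each $d\ge2$ and $0<r<\frac12$, the system $(\Gamma,T,\mu)$ is mixing.}

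\medskip\noindent
It enters only in Step 2 of Lemma \ref{L-Doeblin}, and is not needed for small $r$.

Let $P_\nu$ be the law of $(M_k)_{k\ge0}$ when $x_0$ has law $\nu$. We write $\|P-P'\|_j\in[0,1]$ for the total variation distance between the laws of the first $j$ symbols, $j\le\infty$.

\begin{lemma}\label{L-Close}
Let $\ell,\ell'$ be standard pairs with the same cell, of size $\rho$, and the same density. If $|V-V'|\le\eps$ on $Q^*$, then $\|P_\ell-P_{\ell'}\|_j\le C(j/\rho)^C\eps^c$.
\end{lemma}

\begin{proof}
We may assume $\eps\le(c\rho/j)^C$. By interpolation, $|DV-DV'|\le C\sqrt{\eps/\rho}$ on $Q$. Put $\eta=\eps^{1/10}$. By (\ref{Typical}), outside a set of $\ell$-measure $Cj\eta^c/\rho$, the cosines and the clearances up to time $j$, as well as $\dist(z_0,\partial Q)$, are at least $\eta$.

For such an orbit, Proposition \ref{P-Shadow} gives a path issued from $V'$, with the same word and the same $z_j$, at distance at most $C\eps/\eta$. This path is an orbit starting from $Q$. By (\ref{Dist}), the two image densities $fJ$ at $z_j$ have ratio $1+O(\eps^{1/4})$. Integrating over $z_j$ and summing over words gives the result.
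\end{proof}

The next lemma says that the last $j$ symbols almost determine the law of the following one.

\begin{lemma}\label{L-Markov}
For each $j$ there is a stochastic kernel $\Pi(w,M)$, defined on words $w$ of length $j$, such that every $K$-proper $\nu$ satisfies
\[
\sum_{w,M}|P_\nu(wM)-P_\nu(w)\Pi(w,M)|\le CKe^{-cj}.
\]
\end{lemma}

\begin{proof}
We may assume that $j$ is large. Let $m=iN$ be the multiple of $N$ closest to $j/2$, and write $w=w'w''$ with $w'$ of length $m$. Let $\sigma\asymp e^{-bj}$ be a cell size, where $b$ is a small constant, and let $q\ni z_m$ be the cell of size $\sigma$.

We make two choices that do not depend on $\nu$. For each $w$, let $q(w)$ be the value of $q$ for some path with word $w$. For each $(w',q)$, choose if possible a standard pair on $q$, with uniform density, whose front consists of final states of paths with word $w'$. Let $P_{w',q}$ be the law of its symbols (an arbitrary law if there is no such pair).

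Put $k=\lfloor m/2\rfloor$. By (\ref{Typical}) and properness, outside an event of probability $CKe^{-cj}$ we have
\[
\Lambda_{0,k},\ \Lambda_{k,m},\ \Lambda_{m,j}\ge e^{c_3j},\qquad\rho_i\ge\sqrt\sigma,\qquad\dist(z_m,\partial q)\ge\sigma^2,
\]
where $c_3$ does not depend on $b$. In that case $\theta_m\ge\sigma$. If $b$ is small, the first part of Lemma \ref{L-Two} then shows that $q=q(w)$. Its second part shows that the front of $\ell_i$ and the chosen front differ by at most $Ce^{-c_3j/4}$ on $q^*$. Moreover, the density of $\ell_i$ is constant on $q$ up to a factor $1+O(\sqrt\sigma)$. The last two properties depend only on $(\ell_i,w',q)$.

Condition on $(\ell_i,w',q)$ and apply Lemma \ref{L-Close}. For small $b$, the law of $(q,w,M_j)$ is within $CKe^{-cj}$ of $\nu(w',q)P_{w',q}(w''M)$. Restricting both laws to $q=q(w)$, we get
\[
\sum_{w,M}\big|P_\nu(wM)-\nu(w',q(w))P_{w',q(w)}(w''M)\big|\le CKe^{-cj}.
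\]
Summing over $M$ gives the corresponding approximation of $P_\nu(w)$. The lemma follows, with $\Pi(w,M)=P_{w',q(w)}(M\,|\,w'')$.
\end{proof}

Let $\nu,\nu'$ be $K$-proper. Couple their first $j_0$ symbols optimally. As long as the two words agree, couple the next symbols optimally according to their conditional laws. Both words equal $w$ with probability at most $\min(P_\nu(w),P_{\nu'}(w))$. So by Lemma \ref{L-Markov}, the first disagreement occurs at the index $j\ge j_0$ with probability at most $CKe^{-cj}$. In particular
\begin{equation}\label{Extend}
\|P_\nu-P_{\nu'}\|_\infty\le\|P_\nu-P_{\nu'}\|_{j_0}+CKe^{-cj_0}.
\end{equation}

\begin{lemma}\label{L-Doeblin}
There is a constant $p_0>0$ with the following property. For each $j$ and each $r\le r_1$ there is a multiple $n$ of $N$, bounded independently of $r$, such that $\|P_{T^n\nu}-P_{T^n\nu'}\|_j\le1-p_0$ for all proper $\nu,\nu'$.
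\end{lemma}

\begin{proof}
Fix a small $\rho_*$ with $K_0\rho_*^a\le\frac12$. At least half of a proper mixture consists of pairs of size $\ge\rho_*$. It is therefore enough to treat two such pairs $\ell,\ell'$.

\emph{Step 1: small $r$.} Call $M\in\cL$ \emph{clean} if no lattice point other than $0$ and $M$ lies within distance $3$ of $[0,M]$. We claim that, for each cap of radius $\alpha$ and for $r$ small in terms of $\alpha$,
\begin{equation}\label{Clean}
\sum_{M\ \mathrm{clean},\ M/|M|\in\,\mathrm{cap}}|M|^{1-d}\ge c_\alpha>0.
\end{equation}
Let $m=rM\in\Z^d$ be primitive, with $M$ not clean and, say, $m_1=h=\max|m_i|$. There is an integer $0<l<h$ such that all the numbers $lm_i/h$ are within $6r$ of $\Z$. They are not all integers, so $h/\gcd(l,h)\ge1/(6r)$. For given $l$ and $h$, this leaves a proportion at most $(18r)^{d-1}$ of the residues of $(m_2,\dots,m_d)$ modulo $h$. Hence at most $C\eps R^d$ such vectors have length at most $R=\eps r^{1-d}$. For large $R$, at least $c\alpha^{d-1}R^d$ primitive vectors of length at most $R$ point into the cap. Taking $\eps$ small gives (\ref{Clean}).

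Let $z_0$ be the center of a ball of radius $c\rho_*$ contained in the cell of $\ell$, and let $e$ be the outgoing velocity at $z_0$. Define $e'$ in the same way for $\ell'$, and pick $e''\in S$ at distance $\ge1$ from $e$ and $e'$. Let $M_0$ and $M_1$ be clean, with directions within $\alpha$ of $e$ and $e''$ respectively. Put $z_2=-M_1/|M_1|$, and solve $z_1=(v_2-v_1)/|v_2-v_1|$; for small $r$ the right side is a contraction in $z_1$. This gives a path of length $2$ with cosines $\ge\rho_*$ and $|v_0-V(z_0)|\le\alpha+Cr$.

For a small constant $\alpha$, Proposition \ref{P-Shadow} applies. The paths it produces are orbits, because $M_0$ and $M_1$ are clean. By (\ref{Jac}),
\[
T^2\ell\ge c\sum_{M_0,M_1}|M_0|^{1-d}|M_1|^{1-d}\,\ell_{M_0,M_1}.
\]
Here $\ell_{M_0,M_1}$ is a standard pair with uniform density on the cell of a fixed size containing $-M_1/|M_1|$, and its front is within $Cr$ of $M_1/|M_1|$. The same holds for $\ell'$, with the same vectors $M_1$. By (\ref{Clean}) and Lemma \ref{L-Close}, the two laws of $(M_2,\dots,M_{N+j})$ have a common part of mass at least $c(1-Cj^Cr^c)$. This proves the lemma, with $n=N$, for $r\le r_0(j)$.

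\emph{Step 2: $r_0(j)\le r\le r_1$.} The standard pairs of size $\ge\rho_*$ form a set $\mathcal K$ that does not depend on $r$ and is compact for the uniform convergence of $V$ and $f$. Almost every trajectory from a pair avoids tangencies. So the law of any finite number of symbols $rM_k\in\Z^d$ depends continuously on $(\ell,r)$. By (\ref{Extend}), for fixed $r$ the map $\ell\mapsto P_\ell$ is continuous in total variation. The same holds with $\rho_*/2$ in place of $\rho_*$.

We show that $P_\ell\ll P_\mu$. For a rotation $O$ close to the identity, define $\ell_O$ by replacing $V$ with $OVO^{-1}$ and keeping $Q$ and $f$. Subdividing $Q$ once shows that $P_{\ell_O}\to P_\ell$ as $O\to I$. On a front, the derivative of $\theta$ in the direction $V+\theta z$ is at most $\theta^2-1$, and $\theta=1$ at one point at most. Hence $\theta$ has an absolutely continuous law. Since the orthogonal group acts transitively on the level sets of $\theta$ in $\Gamma$, the average of $\ell_O$ over a neighborhood of $I$ is absolutely continuous with respect to $\mu$. Thus $P_\ell$ is a limit in total variation of absolutely continuous laws, and $P_\ell\ll P_\mu$.

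By (M), $\|P_{T^n\ell}-P_\mu\|_j\to0$ as $n\to\infty$, and by compactness the convergence is uniform on $\mathcal K$. For some multiple $n$ of $N$, this distance is $<\frac14$ on $\mathcal K$, and this remains true for nearby radii. Finitely many such neighborhoods cover $[r_0(j),r_1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-Mix}]
Let $\Delta_n$ be the supremum of $\|P_{T^n\nu}-P_{T^n\nu'}\|_\infty$ over proper $\nu,\nu'$, and set $\Delta_n=1$ for $n<0$. Choose $j_0$ so that the error term in (\ref{Extend}), with $K=K_0$, is at most $p_0/2$. Let $n_0$ be the time given by Lemma \ref{L-Doeblin} for $j=j_0$.

Couple $T^{n_0}\nu$ and $T^{n_0}\nu'$ as described before (\ref{Extend}). Let $j^*\ge j_0$ be the number of symbols revealed when a disagreement is first seen. Then $j^*=\infty$ with probability at least $p_0/2$, and $j^*=j$ with probability at most $Ce^{-cj}$.

If $j^*<\infty$, draw the two chains independently from their conditional laws given the revealed words. Let $\rho,\rho'$ be their sizes at generation $i=\lceil j^*/N\rceil$. Given the chains up to that generation, both laws are proper again at time
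\[
R=n_0+iN+N\lceil C\log(1/\min(\rho,\rho'))\rceil.
\]
Hence $\Delta_n\le\sup\E(\one_{j^*<\infty}\Delta_{n-R})$ for $n\ge n_0$. By properness, the event $\{j^*=j,\ R>n\}$ has probability at most $C\min(e^{-cj},e^{-c(n-j)})$. So $R$ has an exponential tail on $\{j^*<\infty\}$, and $\E(\one_{j^*<\infty}e^{c_4R})\le1$ for a small constant $c_4$. By induction on $n$, $\Delta_n\le e^{-c_4(n-n_0)}$.

Now start the chain from $\mu$ and condition on it up to generation $i$, which determines $M_0,\dots,M_{iN-1}$. The conditional law of $(M_k)_{k\ge iN+n}$ is within $\min(1,C\rho_i^{-C}e^{-cn})$ of $P_\mu$. The expectation of this bound is at most $Ce^{-cn}$, uniformly in $i$. By stationarity, this proves (i).

By Lemma \ref{L-Two} and (\ref{Typical}),
\begin{equation}\label{Coding}
\hbox{$M_{-n},\dots,M_{n}$ determine $x_0$ within $Ce^{-cn}$, outside a set of $\mu$-measure $Ce^{-cn}$.}
\end{equation}
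A H\"older function $\phi$ is therefore within $Ce^{-c\alpha n}\|\phi\|_{C^\alpha}$, in $L^1(\mu)$, of a function of these symbols bounded by $\sup|\phi|$. So (ii) follows from (i).
\end{proof}

\section{The long-time limit of the Lorentz gas dynamics}

Let $|\mathbf B^k|$ be the volume of the unit ball of $\R^k$, and define
\begin{equation}\label{Sigma}
\gamma_r=\frac{|\mathbf S^{d-2}|}{2|\mathbf S^{d-1}|}\,r^{d-1}\sum_{m\in\Z^d\ \mathrm{primitive}}\frac{(1-2r|m|)_+^2}{|m|},
\qquad\Sigma_r^2=\frac{\gamma_r}{d\,(1-|\mathbf B^d|r^d)}.
\end{equation}
Since primitive vectors have density $1/\zeta(d)$,
\[
\Sigma_r^2\to\frac{2^{1-d}|\mathbf B^{d-1}|}{d^2(d+1)\zeta(d)}\qquad\hbox{as }r\to0^+.
\]
This is the variance found in \cite{MT}. In particular $c\le\gamma_r\le C$ for $0<r\le r_1$.

\begin{theorem}\label{T-IP}
Let $d\ge2$ and $r_1<\frac12$. Consider any sequence of radii $r\in(0,r_1]$ and any sequence of times $t\to\infty$. Assume that the initial position modulo $\Z^d$ and the initial velocity have probability densities which, extended by $0$ on the obstacle, stay in a compact subset of $L^1(\R^d/\Z^d\times S)$. Then the processes
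\[
[0,1]\ni u\longmapsto\frac{\cX_r(ut)}{\Sigma_r\sqrt{t\log t}}
\]
converge in law in $C([0,1];\R^d)$ to the standard Brownian motion.
\end{theorem}

The theorem applies in particular to any fixed $r<\frac12$ and any absolutely continuous initial law. For $r\to0^+$, it has the following consequence. We put $\xi_k=r^dM_k$, the collisions being numbered from the last one before time $0$. Up to $2r^d$, this is the $k$-th flight vector in the scaling (\ref{Displ}).

\begin{corollary}\label{C-Unif}
Let $r^{d-1}X_r(0)$ and the initial velocity have a fixed probability density $f^{in}$ on $\R^d\times S$, conditioned on $X_r(0)\in Z_r$. Let $\Phi$ be bounded and continuous. Then, as $r\to0^+$:

(i) for each $j$, $\E\Phi(\xi_{n+1},\dots,\xi_{n+j})$ converges uniformly in $n\ge0$;

(ii) with $a(t)=\sqrt{1+t\log(1+t)}$,
\[
\sup_{t\ge0}\big|\E\Phi(\cX_r(t)/a(t))-\E\Phi(\cX_0(t)/a(t))\big|\to0.
\]
\end{corollary}

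The proofs need two estimates on long flights. For fixed $r$, the first one is a case of \cite[Theorem 1]{NSV}; here we need it uniformly in $r$.

\begin{lemma}\label{L-Tail}
(i) As $L\to\infty$, $L\int(s_0-L)_+\,d\mu\to\gamma_r/|\mathbf B^{d-1}|$, uniformly in $0<r\le r_1$.

(ii) For all $k\ge1$ and $L\ge1$, $\mu(s_0>L,\ s_k>L)\le CL^{-2-c}$.
\end{lemma}

\begin{proof}
(i) Put $\lambda=Lr^{-d}$ and take $(y,\omega)$ uniformly distributed in $\R^d/\cL\times S$. By Santal\'o's formula, $|\mathbf B^{d-1}|\int(s_0-L)_+d\mu$ is the probability that the segment $y+[0,\lambda]\omega$ is free.

For a primitive $p\in\cL^*$, let $E_p(b,\lambda)$ be the event that $\dist(p\cdot(y+t\omega),\Z)>b|p|$ for all $t\in[0,\lambda]$. Its probability is the mean over $\omega$ of $(1-2b|p|-\lambda|p\cdot\omega|)_+$. Since $\lambda|p|\ge L$, it equals
\begin{equation}\label{Slab}
\frac{|\mathbf S^{d-2}|}{|\mathbf S^{d-1}|}\,\frac{(1-2b|p|)_+^2}{\lambda|p|}\,\big(1+O(L^{-2})\big).
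\end{equation}
For $b=1$, the sum of the main terms over the pairs $\pm p$ is $\gamma_r/L$.

Call $\omega$ \emph{exceptional} if it has two independent $(A,\lambda)$-resonant vectors $p,p'$. For $d=2$ this forces $r^2\le|p\wedge p'|\le2A^2/\lambda$, which is impossible for large $L$. For $d\ge3$, the exceptional directions have measure at most
\[
\sum_{p,p'}\frac{CA^2}{\lambda^2|p\wedge p'|}\le C_AL^{-2}.
\]
Here we used $\sum|m\wedge m'|^{-1}\le CR^{2d-2}$, the sum being over independent integer vectors of length at most $R$. Indeed, the terms with $\dist(m',\R m)\ge1$ contribute at most $C\sum_mR^{d-1}/|m|$, and there are at most $CR^{d+1}$ other terms, each at most $1$.

On $E_p(1,\lambda)$ the segment is free and $p$ is $(1,\lambda)$-resonant. Bonferroni's inequality and the above sum therefore give the lower bound in (i).

For the upper bound, fix a small $\eps$ and take $A=C/\eps$. Suppose that the segment is free and that $\omega$ is not exceptional. By (T) there is a resonant vector $p$, which we may take primitive. We claim that
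\[
\dist(p\cdot(y+t\omega),\Z)>(1-\eps)|p|\qquad\hbox{for }\eps\lambda\le t\le(1-\eps)\lambda.
\]
Otherwise some $y'$ within $1-\eps$ of $y+t\omega$ has $p\cdot y'\in\Z$. The ellipsoid centered at $y'$, with semi-axes $\eps\lambda$ along $\omega$ and $\eps/2$ across, contains no lattice point. By (T) there is a resonant $p'$ with $p'\cdot y'\notin\Z$. It is independent of $p$, which is a contradiction. Thus $(y+\eps\lambda\omega,\omega)\in E_p(1-\eps,(1-2\eps)\lambda)$. By (\ref{Slab}), these events have total probability at most $(\gamma_r+C\eps)/L$ for large $L$. This proves (i).

It follows from (i) that, uniformly in $r$,
\begin{equation}\label{Moments}
\mu(|\xi_0|>L)\le CL^{-2},\qquad
\int_{|\xi_0|\le L}|\xi_0|^2d\mu=\Big(\frac{2\gamma_r}{|\mathbf B^{d-1}|}+o(1)\Big)\log L.
\end{equation}

(ii) If $s_0>L$, then $v_1$ lies in a set of measure at most $C/L$, by Lemma \ref{L-Lattice}(ii). Disintegrate the law $\mu$ of $x_1$ into constant fronts. Propositions \ref{P-Crude} and \ref{P-Rare} give
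\[
\mu(s_0>L,\ s_k>L)\le CL^{-1}[\one_{s_0>L}\circ T^{k-1}]\le C_\eps e^{\eps k}L^{-2-c}.
\]
On the other hand, Theorem \ref{T-Mix} and (\ref{Moments}) bound the same probability by $C(L^{-4}+e^{-ck})$. Use the second bound for $k\ge A\log L$, with $A$ a large constant, and the first one otherwise, with $\eps$ small in terms of $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-IP}]
We use truncation and blocking, as in \cite{CD}. All estimates are uniform in $r$. Until Step 3 the underlying measure is $\mu$.

\emph{Step 1: covariances.} By (\ref{Moments}) and Lemma \ref{L-Tail}(ii), for $L,L'\ge1$ and $k\ge1$,
\[
\mu(|\xi_0|>L,\ |\xi_k|>L')\le C\min\big(\max(L,L')^{-2},\min(L,L')^{-2-c}\big)\le C(LL')^{-1-c'}.
\]
So $|\xi_0||\xi_k|$ has a bounded moment of some order greater than $1$, both under the joint law and under the product of the marginals. H\"older's inequality and Theorem \ref{T-Mix}(i) then give
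\begin{equation}\label{Cov}
|\mathrm{Cov}(\phi(\xi_0),\psi(\xi_k))|\le Ce^{-ck}\qquad\hbox{whenever }|\phi(\xi)|,|\psi(\xi)|\le|\xi|.
\end{equation}

\emph{Step 2: discrete time.} Put $\sigma_r^2=\gamma_r/(d|\mathbf B^{d-1}|)$. We show that $(\sigma_r^2n\log n)^{-1/2}\sum_{k<un}\xi_k$ converges to Brownian motion as $n\to\infty$.

With probability $1-O(\log^{-2}n)$, each $\xi_k$ with $k<n$ equals $\xi_k'=\xi_k\one_{|\xi_k|\le\sqrt n\log n}$. By the symmetries of $\Z^d$ and (\ref{Moments}), $\xi_k'$ is centered and has covariance matrix $(\sigma_r^2+o(1))(\log n)I$.

Divide $[0,n)$ into alternating blocks of length $\lceil\log^3n\rceil$ and gaps of length $\lceil\log^2n\rceil$. By Theorem \ref{T-Mix}(i) and Berbee's coupling lemma \cite{B}, the sums of $\xi'_k$ over the blocks coincide with independent copies of themselves, outside an event of probability $Cne^{-c\log^2n}$. The same holds for the gaps. By (\ref{Cov}), the gaps have total variance $O(n)$, so they are negligible by Kolmogorov's inequality. The blocks have total covariance $n\log n\,(\sigma_r^2I+o(1))$.

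On a block and the next gap, $\sum|\xi_k'|\le o(\sqrt n)+Z$, where $Z$ is the sum of those $|\xi_k'|$ that exceed $\sqrt n/\log^4n$. By (\ref{Moments}) and (\ref{Cov}), the sum of $\E Z^2$ over all blocks is $O(n\log\log n)$. This gives Lindeberg's condition, and shows that the oscillations inside blocks and gaps are negligible. The invariance principle for triangular arrays of independent variables completes this step.

\emph{Step 3: continuous time and initial data.} By (\ref{Coding}) and (\ref{Moments}), $s_0=r^d|M_0+z_1-z_0|$ can be approximated in $L^1(\mu)$ by bounded functions of finitely many symbols, uniformly in $r$. So Theorem \ref{T-Mix} gives the law of large numbers for $\sum_{k<n}s_k$, with mean
\[
\bar s=(1-|\mathbf B^d|r^d)/|\mathbf B^{d-1}|.
\]
Also, $\max_{k\le n}s_k=o(\sqrt{n\log n})$ in probability. Since $\Sigma_r^2=\sigma_r^2/\bar s$, a time change proves the theorem for a particle that starts from a collision with law $\mu$.

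In general, the last collision before time $0$ has a density with respect to $\mu$. Up to a constant factor, this density is $s_0$ times the average of the initial density along the flight from $z_0$ to $M_0+z_1$. By compactness, the initial densities can be approximated in $L^1$ by finitely many Lipschitz functions. By (\ref{Coding}) and (\ref{Moments}), the density of the last collision is thus approximated in $L^1(\mu)$, uniformly, by bounded functions of finitely many symbols. By Theorem \ref{T-Mix}(i), such a function is asymptotically independent of $(\xi_k)_{k\ge\log n}$. The first $\log n$ flights are negligible, so the limit is unchanged.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C-Unif}]
Take any sequence $r\to0^+$. The initial densities modulo $\Z^d$ converge in $L^1$ to $\int f^{in}dx$. This is clear for $f^{in}\in C_c$, and follows in general by density. So the hypothesis of Theorem \ref{T-IP} holds.

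(i) By \cite{MS}, the expectation converges as $r\to0^+$ for each $n$. By Theorem \ref{T-Mix} and Step 3 above, it converges as $n\to\infty$ uniformly in $r$. These two facts imply that the convergence as $r\to0^+$ is uniform in $n$.

(ii) It is enough to consider a sequence of times $t$ that converges in $[0,\infty]$. If the limit is finite, the difference tends to $0$ by \cite{MS}, since the trajectories are $1$-Lipschitz. If it is infinite, both terms tend to the same Gaussian integral, by Theorem \ref{T-IP} and \cite{MT}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBT} P. B\'alint, H. Bruin, D. Terhesiu, Periodic Lorentz gas with small scatterers, Probab. Theory Related Fields 186 (2023); arXiv:2107.10529.

\bibitem{BCST} P. B\'alint, N. Chernov, D. Sz\'asz, I. P. T\'oth, Multi-dimensional semi-dispersing billiards: singularities and the fundamental theorem, Ann. Henri Poincar\'e 3 (2002) 451--482.

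\bibitem{BT} P. B\'alint, I. P. T\'oth, Exponential decay of correlations in multi-dimensional dispersing billiards, Ann. Henri Poincar\'e 9 (2008) 1309--1369.

\bibitem{B} H. Berbee, Random Walks with Stationary Increments and Renewal Theory, Math. Centre Tracts 112, Amsterdam, 1979.

\bibitem{CG} E. Caglioti, F. Golse, The Boltzmann-Grad limit of the periodic Lorentz gas in two space dimensions, C. R. Math. Acad. Sci. Paris 346 (2008); arXiv:0710.0716.

\bibitem{C} N. Chernov, Decay of correlations and dispersing billiards, J. Stat. Phys. 94 (1999) 513--556.

\bibitem{CD} N. Chernov, D. Dolgopyat, Anomalous current in periodic Lorentz gases with infinite horizon, Russian Math. Surveys 64 (2009) 651--699.

\bibitem{D} C. P. Dettmann, New horizons in multidimensional diffusion: the Lorentz gas and the Riemann hypothesis, J. Stat. Phys. 146 (2012) 181--204.

\bibitem{H} J. H\aa stad, Dual vectors and lower bounds for the nearest lattice point problem, Combinatorica 8 (1988) 75--81.

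\bibitem{MS} J. Marklof, A. Str\"ombergsson, The Boltzmann-Grad limit of the periodic Lorentz gas, Ann. of Math. 174 (2011) 225--298.

\bibitem{MT} J. Marklof, B. T\'oth, Superdiffusion in the periodic Lorentz gas, Comm. Math. Phys. 347 (2016) 933--981.

\bibitem{NSV} P. N\'andori, D. Sz\'asz, T. Varj\'u, Tail asymptotics of free path lengths for the periodic Lorentz process: on Dettmann's geometric conjectures, Comm. Math. Phys. 331 (2014) 111--137.

\bibitem{SC} Ya. G. Sinai, N. Chernov, Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls, Russian Math. Surveys 42 (1987) 181--207.

\bibitem{SV} D. Sz\'asz, T. Varj\'u, Limit laws and recurrence for the planar Lorentz process with infinite horizon, J. Stat. Phys. 129 (2007) 59--80.

\bibitem{Y} L.-S. Young, Statistical properties of dynamical systems with some hyperbolicity, Ann. of Math. 147 (1998) 585--650; Recurrence times and rates of mixing, Israel J. Math. 110 (1999) 153--188.

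\bibitem{Ex} Explicit examples of dispersing billiards on the torus with finite horizon and no corner points, preprint, arXiv:2612.15017.

\end{thebibliography}
\end{document}
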